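\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ci}{\mathrm{i}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\hL}{\widehat{L}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\dn}{\langle n\rangle}
\DeclareMathOperator{\sech}{sech}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title{A geometric mechanism of Fermi acceleration:\\ unbounded energy in the driven elliptic billiard}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a particle bouncing elastically inside an ellipse whose semi-axes $a(t)>b(t)$ are periodic in time. When $a$ and $b$ are analytic, we prove that there is a trajectory whose energy tends to infinity if and only if the wall is not at rest. No smallness or genericity is assumed, and the table is an exact ellipse at all times. The energy of the trajectory grows like a power of time.

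The proof combines the inner and the outer dynamics of the normally hyperbolic cylinder formed by the motions along the major axis. Every frozen table is integrable, so the outer dynamics acts only at a higher order, which depends on the driving. We compute the Melnikov potential to that order and use its complex singularities to show that the reduced Poincar\'e function is never constant.
\end{abstract}

\section{Introduction}

Our purpose is to use the geometric mechanism of diffusion, in the form given by Delshams and Huguet \cite{DH}, to decide whether a periodically driven elliptic billiard can accelerate a particle to infinite energy.

The question of whether a periodically moving wall can supply unlimited energy to a particle, called \emph{Fermi acceleration}, goes back to Ulam \cite{U}. In one dimension the answer is negative for smooth motions of the wall, because KAM curves confine the energy \cite{P,LL}. It is also negative for a disc whose radius changes smoothly \cite{KC}. On the other hand, Loskutov, Ryabov and Akinshin \cite{LRA} conjectured that acceleration takes place when the frozen table is chaotic. Gelfreich and Turaev \cite{GT} proved that accelerating trajectories exist, under a non-degeneracy condition, when the frozen tables have a horseshoe that persists over the whole period.

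The ellipse lies between these situations. All its frozen tables are integrable, but no symmetry reduces it to a one-dimensional problem. Its time-dependent perturbations were studied in \cite{KMKC}, and the passage through resonances in \cite{IN}. Lenz, Diakonos and Schmelcher \cite{LDS} found numerically that it does accelerate particles.

The closest rigorous result is due to Dettmann, Fain and Turaev \cite{DFT}. They used the normally hyperbolic invariant manifold (NHIM) formed by the motions along the major axis, and obtained trajectories of unbounded energy after adding a small quartic deformation to the boundary. The deformation is essential in their argument: when it tends to zero, the domain of their scattering map shrinks to a set of lines. To our knowledge, the existence of an accelerating trajectory had not been proved for any smooth periodic driving of the semi-axes of an exact ellipse.

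Our main result is Theorem~\ref{thm:main}, which gives such trajectories under an explicit condition on the driving. The condition holds for \emph{every} analytic driving with $a>b$ that is not constant. This includes the homothetic drivings, in which the shape of the table never changes.

The idea that we take from \cite{DH} is the following. A NHIM carries an inner dynamics, and an outer one produced by homoclinic excursions. The outer dynamics is governed by the \emph{reduced Poincar\'e function}, which is the Melnikov potential evaluated along its \emph{crest}. If this function is not constant along the invariant curves of the inner dynamics, the two dynamics can be combined to cross those curves. For earlier uses of homoclinic excursions to gain energy, following a result of Mather on geodesic flows, see \cite{BT,DLS}.

For the ellipse, the leading term of the reduced Poincar\'e function is constant, and the order of the first non-constant term can be arbitrarily high. The new point is that all the relevant terms are \emph{moments}, with respect to time, of the trajectories through the foci. We show that each moment has a single pole per period in the complex domain, with an explicit leading coefficient. This rules out every possible cancellation.

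Some other tools are borrowed. The scaling transformation of Section~\ref{sec:setup} is classical, see \cite{BK}. Complex singularities of Melnikov sums were used for static perturbations of the ellipse by Delshams and Ram\'{\i}rez-Ros \cite{DR}. Since our crests may be degenerate, we do not construct a scattering map. We join the excursions by the variational method of Bessi \cite{B}, which needs only the values of the potential.

In Section~\ref{sec:setup} we describe the model and state the result. Section~\ref{sec:proof} contains the proof, divided into four parts.

\section{Set up and main result}\label{sec:setup}

Let $a(t)>b(t)>0$ be $C^\infty$ functions with a common period. A particle moves freely in the domain
\[
\frac{x_1^2}{a(t)^2}+\frac{x_2^2}{b(t)^2}\le 1 .
\]
At an impact, its tangential velocity is preserved and its normal velocity relative to the wall is reversed. Its energy is $E=|\dot x|^2/2$. The reflection law says that the action $\frac12\int|\dot x|^2dt$ is stationary with respect to the positions and the times of the impacts.

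We introduce the functions
\[
\beta=b/a,\qquad k=a^3\ddot a ,
\]
and the variables $X=x/a$ and $\theta=\int dt/a^2$. A direct computation gives $X_\theta=a\dot x-\dot a x$ and
\begin{equation}\label{eq:scaling}
\tfrac12|\dot x|^2dt=\tfrac12\left(|X_\theta|^2-k|X|^2\right)d\theta+d\left(\tfrac12a\dot a|X|^2\right).
\end{equation}
So the system is equivalent to the oscillator $X_{\theta\theta}+kX=0$ inside the ellipse with semi-axes $1$ and $\beta<1$. As functions of $\theta$, both $\beta$ and $k$ have a period $\Theta>0$.

Given a time $t_*$, let $p,q\in\{1,2,\dots,\infty\}$ be the orders of vanishing at $t_*$ of $\beta-\beta(t_*)$ and of $k-k(t_*)$, respectively.

\begin{theorem}\label{thm:main}
Assume that for some $t_*$ one of the following conditions holds:
\begin{itemize}
\item[(H1)] $p$ is finite and even. In this case put $r=p$.
\item[(H2)] $p=\infty$, and $q$ is finite and even. In this case put $r=q+2$.
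\end{itemize}
Then, for every $0<\alpha<2/(2r-1)$, there is a trajectory, defined for all large $t$, such that $a(t)^2E(t)/t^{\alpha}$ has a finite positive limit as $t\to+\infty$.
\end{theorem}

\begin{cor}\label{cor:analytic}
Let $a>b>0$ be real-analytic with a common period. There is a trajectory with $E(t)\to\infty$ if and only if $a$ and $b$ are not both constant.
\end{cor}

\begin{proof}
If the wall is at rest, $E$ is conserved. If $\beta$ is not constant, (H1) holds at a maximum of $\beta$. Suppose that $\beta$ is constant and $a$ is not. Then $\ddot a$ takes both signs, so $k$ is not constant, and (H2) holds at a maximum of $k$.
\end{proof}

\begin{rem}
Condition (H1) holds with $r=2$ whenever $b/a$ has a non-degenerate critical point. This is an open and dense condition on smooth drivings, and it gives every exponent $\alpha<2/3$. It holds for the harmonic drivings $a=a_0+a_1\sin t$, $b=b_0+b_1\sin(t+t_0)$ unless $b/a$ is constant, because $a\dot b-b\dot a$ is then a trigonometric polynomial of degree one that changes sign.
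\end{rem}

\begin{rem}
We do not claim that the range of $\alpha$ is optimal, and we say nothing about the measure of the set of accelerating trajectories. The assumption $a>b$ keeps the major axis hyperbolic. Tables that pass through a circular shape are not covered.
\end{rem}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Our trajectory spends most of its time bouncing very close to the major axis, with a large speed of order $1/\eps$. From time to time, when the phase of the wall is close to $t_*$, it makes an excursion along a trajectory through the foci. Part~1 describes these excursions and their Melnikov potential. Part~2 shows that the reduced Poincar\'e function is not constant, with a lower bound that is a power of $\eps$. Part~3 shows that the inner dynamics has invariant curves up to any order in $\eps$. Part~4 justifies the Melnikov approximation and joins infinitely many excursions.

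We fix $K>r$ such that $\alpha=2/(2K-1)$, and an integer $M>2K$. The letters $c,C$ denote positive constants independent of $\eps$. We put $\theta=0$ at $t=t_*$, and define $\beta_*$, $e$ and $h>0$ by
\[
\beta_*=\beta(0)=\sech(h/2),\qquad e=\sqrt{1-\beta_*^2}=\tanh(h/2).
\]
The letter $e$ always denotes this eccentricity. Finally, we fix $\lambda<1$ so close to $1$ that
\begin{equation}\label{eq:lambda}
\lambda^2>\exp(-h),\qquad \lambda^{-2}\beta(\theta)^2<2-\beta(\theta)^2\quad\text{for all }\theta .
\end{equation}

\subsection{Part 1. The NHIM and its homoclinic orbits}

We use the fast time $u=(\theta-\theta_\eps)/\eps$, where $\theta_\eps\to0$ will be chosen in Part~2. Between impacts,
\[
X_{uu}+\kappa(u)X=0,\qquad \kappa(u)=\eps^2k(\theta_\eps+\eps u).
\]
We write the $n$-th impact point as $(-1)^nQ(u_n,\eta_n)$, where $Q(u,\eta)=(\cos\eta,\ \beta(\theta_\eps+\eps u)\sin\eta)$. The action of one flight, multiplied by $\eps$, is
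\begin{equation}\label{eq:L}
L(u,\eta,u',\eta')=\frac12\int_u^{u'}\left(|X_u|^2-\kappa|X|^2\right)=\frac{\ell^2}{2\Delta}+\eps^2R(\theta_\eps+\eps u,\Delta,\eta,\eta',\eps).
\end{equation}
Here $\Delta=u'-u$ ranges in a compact subset of $(0,\infty)$, $\ell=|Q(u,\eta)+Q(u',\eta')|$ is the length of the chord, and $R$ is smooth and $\Theta$-periodic in its first argument.

All the chords used below are uniformly transversal to the wall, whose velocity in the time $u$ is $O(\eps)$. So for small $\eps$ the flights stay inside the table, and the stationary sequences of $\sum L$ that we construct are billiard trajectories.

The function $L$ is invariant under $(\eta,\eta')\mapsto(\eta+\pi,\eta'+\pi)$ and under $(\eta,\eta')\mapsto(-\eta,-\eta')$. The motions with $\eta_n\equiv0$, or equivalently $\eta_n\equiv\pi$, form the NHIM, which we call \emph{the axis}. Near it,
\begin{equation}\label{eq:axis}
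\ell=2-\tfrac12(\eta^2+\eta'^2)+\tfrac14(\beta\eta+\beta'\eta')^2+\cdots,
\end{equation}
where $\beta,\beta'$ are the values at the two impacts.

\paragraph{The static table.} Take $\beta\equiv\beta_*$ and $\kappa\equiv0$. The trajectories of speed one through the foci, with $\eta_n$ going from $0$ to $\pi$, are
\begin{equation}\label{eq:hom}
\cos\eta_n=-\tanh\sigma_n,\qquad u_n=v+\frac{2\sigma_n}{h}-z_n,\qquad\text{where }\ \sigma_n=s+nh,\quad z_n=e\tanh\sigma_n .
\end{equation}
We use the parameters $(v,s)\in\rr^2$ as coordinates for the impact $\xi=(u_0,\eta_0)\in\rr\times(0,\pi)$. To check \eqref{eq:hom}, put $\sigma_n^\pm=\sigma_n\pm h/2$. The addition formulas give
\begin{equation}\label{eq:chord}
Q_n+Q_{n+1}=\ell_n\,(-\tanh\sigma_n^+,\ \sech\sigma_n^+),\qquad
\ell_n=\frac{2\cosh^2\sigma_n^+}{\cosh\sigma_n\cosh\sigma_{n+1}}=2+z_n-z_{n+1}.
\end{equation}
Thus $u_{n+1}-u_n=\ell_n$. The sum of the unit vectors in \eqref{eq:chord} for the indices $n-1$ and $n$ is
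\[
\mathbf n_n=\frac{(-\sinh2\sigma_n,\ 2\cosh\sigma_n\cosh(h/2))}{\cosh\sigma_n^+\cosh\sigma_n^-}.
\]
This vector is normal to the ellipse at $Q_n$, which is the reflection law. We introduce the weights
\[
g_n=\tfrac12(\tanh\sigma_n^+-\tanh\sigma_n^-),\qquad\text{which satisfy}\qquad \sum_{n\in\zz}g_n=1,\quad 1-eg_n=\frac{\beta_*^2}{1-z_n^2}.
\]
From the formula for $\mathbf n_n$ we obtain
\begin{equation}\label{eq:weights}
\mathbf n_n\cdot(0,\sin\eta_n)=\frac{2\beta_*}{e}\,g_n,\qquad \mathbf n_n\cdot Q_n=2(1-eg_n).
\end{equation}

These homoclinic orbits survive a constant elastic force, by an integrability result that goes back to Jacobi.

\begin{lemma}\label{lem:frozen}
Let $\beta$ and $\kappa$ be constant, and fix a value of the energy $\frac12(|X_u|^2+\kappa|X|^2)$. Suppose that these three numbers are within a small distance $\delta'$ of $\beta_*$, $0$ and $\frac12$. Then through each $\xi$ in a given compact set passes an orbit of this energy that is homoclinic to the axis. It depends smoothly on $\xi$ and on the parameters, and differs from \eqref{eq:hom} by $O(\delta'(1+|n|))$. Its angles and flight times converge to those of the axis at the rate $O(\lambda^{2|n|})$, together with their first derivatives.
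\end{lemma}

\begin{proof}
The function $I=(X\wedge X_u)^2-(1-\beta^2)\left((\partial_uX_2)^2+\kappa X_2^2\right)$ is constant during the flights and vanishes on the axis. On the wall, with $p_\eta=X_u\cdot\partial_\eta Q$, it equals
\[
I=p_\eta^2-(1-\beta^2)\left(|X_u|^2+\kappa\beta^2\right)\sin^2\eta .
\]
So it is also preserved by the reflections. On the energy level, $\{I=0\}$ consists of two smooth graphs over $\eta$, which cross at the hyperbolic orbit on the axis. Its stable and unstable curves lie in these graphs, and therefore coincide. The estimates follow from the stable manifold theorem with parameters, since the contraction rate is close to $\exp(-h)<\lambda^2$.
\end{proof}

\paragraph{The Melnikov potential.} Let $F(u)$ be a polynomial. By \eqref{eq:weights}, the first variation of the action of \eqref{eq:hom} when $F$ is added to $\beta$ is $(2\beta_*/e)\MM_1[F]$, where
\[
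\MM_1[F](v,s)=\sum_{n\in\zz}g_nF(u_n).
\]
When $F$ is added to $\kappa$, the contribution of the axis has to be subtracted. Let $\mathcal G_F$ be a polynomial such that
\begin{equation}\label{eq:gauge}
\mathcal G_F(u+2)-\mathcal G_F(u)=-\frac12\int_0^2F(u+x)(x-1)^2dx .
\end{equation}
It is unique up to a constant. With $X(u)$ the trajectory \eqref{eq:hom}, we define
\[
\HH[F](v,s)=\lim_{n\to\infty}\left(-\frac12\int_{u_{-n}}^{u_n}F\,|X|^2du-\mathcal G_F(u_n)+\mathcal G_F(u_{-n})\right).
\]
The convergence is exponential at each end.

Let us compute $\HH[1]$, for which $\mathcal G_1=-u/6$. The $n$-th chord meets a focus at the distances $1+z_n$ and $1-z_{n+1}$ from its ends. On a segment of length $l$ with ends $X'$ and $X''$, the integral of $|X|^2$ is $l(|X'|^2+|X''|^2)/2-l^3/6$. Also $|Q_n|^2=\beta_*^2+z_n^2$. It follows that the integral of $|X|^2-\frac13$ over the chord is $\frac13(z_n^3-z_n)-\frac13(z_{n+1}^3-z_{n+1})$. Summing over $n$ gives $\HH[1]=-e\beta_*^2/3$. We normalize
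\[
\MM_2[F]=-\frac{3}{e\beta_*^2}\,\HH[F].
\]

Now put
\[
f_1(\theta)=\frac{2\beta_*}{e}\,(\beta(\theta)-\beta_*),\qquad f_2(\theta)=-\frac{e\beta_*^2}{3}\,(k(\theta)-k(0)).
\]
They vanish at $0$ to the orders $p$ and $q$. Let $F_1$ and $F_2$ be the Taylor polynomials of degree $M$ at $u=0$ of $f_1(\theta_\eps+\eps u)$ and $\eps^2f_2(\theta_\eps+\eps u)$, without their constant terms. The \emph{Melnikov potential} is
\begin{equation}\label{eq:melnikov}
\LL_\eps(v,s)=\MM_1[F_1](v,s)+\MM_2[F_2](v,s).
\end{equation}

\subsection{Part 2. Outer dynamics (reduced Poincar\'e function)}

The operators $\MM_i$ commute with the translations of time. Hence
\[
\MM_i[F](v,s)=\sum_{j\ge0}\frac{F^{(j)}(v)}{j!}\,\mu_{i,j}(s),\qquad \mu_{i,j}(s)=\MM_i[u^j](0,s),\qquad\mu_{i,0}=1 .
\]
The \emph{moments} $\mu_{i,j}$ have period $h$, because $s\mapsto s+h$ only relabels the impacts. The change $(v,s)\mapsto(-v,-s)$ reverses time, up to a symmetry of the table. So $\mu_{i,j}(-s)=(-1)^j\mu_{i,j}(s)$.

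\begin{lemma}\label{lem:poles}
The moments extend to meromorphic functions of $s$, with poles only in $\ci\pi/2+h\zz+\ci\pi\zz$. Put $Z=-e\tanh s$. For $j\ge1$, as $s\to\ci\pi/2$,
\begin{equation}\label{eq:poles}
\frac{\mu_{1,j}}{Z^j}\to\frac1e,\qquad \frac{\mu_{2,j}}{Z^j}\to\frac{6}{e(j+1)(j+2)}=\frac6e\int_0^1(1-x)x^j\,dx .
\end{equation}
Moreover, $\mu_{1,1}=\mu_{2,1}$.
\end{lemma}

\begin{proof}
The series $\MM_1[F]$ converges locally uniformly in complex $s$, away from the zeros of $\cosh\sigma_n$ and $\cosh\sigma_n^+$. The function $\tanh\sigma_n^+$ enters it multiplied by $\frac12(F(u_n)-F(u_{n+1}))$. By \eqref{eq:chord}, this factor vanishes where $\cosh\sigma_n^+=0$, so those singularities are removable. At $s=\ci\pi/2$ only the term $n=0$ is singular. There $u_0=Z+O(1)$ and $g_0\to1/e$, which gives the first limit.

For $\HH$, take a polynomial $P$ with $P''=F$. On each chord $(|X|^2)_{uu}=2$. By \eqref{eq:weights}, $(|X|^2)_u$ jumps by $-4(1-eg_n)$ at the $n$-th impact. Integrating by parts twice,
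\[
-\frac12\int_{u_{-n}}^{u_n}F|X|^2du=2\sum_{-n\le j<n}(1-eg_j)P(u_j)+\Psi(u_n)-\Psi(u_{-n})+o(1),
\]
where $\Psi=P-\frac12P'-\int P$. The same computation on one chord of the axis shows that $\Phi=\mathcal G_F-\Psi$ satisfies $\Phi(u+2)-\Phi(u)=2P(u)$. Let $u_n^\infty$ be obtained from $u_n$ by replacing $z_n$ with $e$ if $n\ge0$, and with $-e$ if $n<0$. The sums of $P(u_n^\infty)$ telescope, and we get
\[
\HH[F]=2\sum_{n\in\zz}\big(P(u_n)-P(u_n^\infty)\big)+\Phi(u_0^\infty+2e)-\Phi(u_0^\infty)-2e\,\MM_1[P].
\]
This gives the continuation. Near $s=\ci\pi/2$ we have
\[
\HH[F]=2(1-eg_0)P(u_0)+O(1)=\frac{2\beta_*^2P(u_0)}{1-Z^2}+O(1).
\]
Taking $P=u^{j+2}/((j+1)(j+2))$ gives the second limit.

In the formulas for $\MM_1$ and $\HH$, the change $s\mapsto s+\ci\pi$ has the same effect as $v\mapsto v+2\pi\ci/h$. So $\mu_{1,1}-\mu_{2,1}$ has the periods $h$ and $\ci\pi$. By \eqref{eq:poles} it has no poles. It is therefore constant, and it vanishes because it is odd.
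\end{proof}

The hypotheses of Theorem~\ref{thm:main} leave three cases. In each of them we choose the center $\theta_\eps$ of the excursions, and two scales $\delta$ and $\chi$.
\begin{itemize}
\item[(I)] $p$ is finite and $p\le q+2$. We take $\theta_\eps=0$ and $\delta=\chi=\eps^p$.
\item[(II)] $q$ is finite and even, and $q+2<p$. We take $\theta_\eps=0$ and $\delta=\chi=\eps^{q+2}$.
\item[(III)] $q$ is odd and $q+2<p<\infty$. Since $p-q$ is odd, the equation $f_1'+\eps^2f_2'=0$ has a solution with $|\theta_\eps|\asymp\eps^{2/(p-q)}$, which is a smooth function of $\eps^{2/(p-q)}$. We take
\[
\varrho=\eps/\theta_\eps,\qquad\delta=\eps|\theta_\eps|^{p-1},\qquad\chi=\delta\varrho^2 .
\]
Here $p\ge4$, and $\varrho\to0$ because $p-q\ge3$.
\end{itemize}
In all cases the coefficients of $F_1$ and $F_2$ are $O(\delta)$, and $\delta\ge c\eps^r$. Put $\delta'=\delta+\eps^2+|\beta(\theta_\eps)-\beta_*|$. Then, for every $C$,
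\begin{equation}\label{eq:scales}
\delta\delta'|\log\eps|^C=o(\chi),\qquad \eps^K\left(1+|\theta_\eps|/\eps\right)=o(\chi).
\end{equation}
This is clear in cases (I) and (II). In case (III) it follows from $\delta'/\varrho^2=O(\theta_\eps^2)$ and $\chi|\varrho|=\eps^4|\theta_\eps|^{p-4}\ge\eps^p$.

\begin{prop}\label{prop:outer}
There are a sign $\pm$ and a constant $R_0$ with the following property. For all small $\eps$ there is a rectangle $D_\eps=\{|v|\le R_0,\ s_\eps\le s\le s_\eps+h\}$, with $s_\eps\in[0,h]$, such that
\[
\min_{\partial D_\eps}(\pm\LL_\eps)-\min_{D_\eps}(\pm\LL_\eps)\ge c\chi .
\]
\end{prop}

\begin{proof}
The sign is that of the leading Taylor coefficient of $f_1$ in cases (I) and (III), and of $f_2$ in case (II). Changing the signs of both functions if necessary, we suppose that it is $+$. The \emph{reduced Poincar\'e function} is
\[
\LL^*_\eps(s)=\min_{|v|\le R_0}\LL_\eps(v,s),
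\]
and the points where this minimum is attained form the crest. We shall show, for large $R_0$, that $\LL_\eps(\pm R_0,s)\ge\LL_\eps^*(s)+c\chi$, and that the oscillation of $\LL_\eps^*$ is at least $c\chi$. It then suffices to take for $s_\eps$ a maximum point of $\LL^*_\eps$.

\emph{Cases (I) and (II).} Here $\LL_\eps/\chi$ converges, uniformly on compact sets, to a positive multiple of
\[
\mathcal P=\MM_1[u^p]+B\,\MM_2[u^{p-2}]\quad\text{in case (I)},\qquad \mathcal P=\MM_2[u^q]\quad\text{in case (II)}.
\]
The constant $B$ is real and may vanish. In both cases $\mathcal P$ is a monic polynomial in $v$, of even degree $n\ge2$. So we only have to prove that $\min_{v\in\rr}\mathcal P(v,s)$ is not constant.

Suppose that it equals a constant $P_0$. Then the discriminant of $\mathcal P-P_0$ with respect to $v$ vanishes for real $s$, and hence for $|\operatorname{Im}s|<\pi/2$. Therefore the monic polynomial
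\[
\mathcal P_\infty(v)=\lim_{s\to\ci\pi/2}Z^{-n}\big(\mathcal P(Zv,s)-P_0\big)
\]
has a multiple complex root.

In case (I), \eqref{eq:poles} gives $e\,\mathcal P_\infty=(v+1)^p-(1-e)v^p$, whatever the value of $B$. This polynomial has $p$ distinct roots, a contradiction.

In case (II), \eqref{eq:poles} gives
\[
\mathcal P_\infty(v)=\frac6e\,v^q\left(V(1/v)-\frac12+\frac e6\right),\qquad V(w)=\int_0^1(1-x)(1+wx)^q\,dx ,
\]
and $\mathcal P_\infty(0)\ne0$. So there is a complex $w$ with $V'(w)=0$ and $V(w)=\frac12-\frac e6>\frac13$. From
\[
(q+1)(q+2)\,w^2V=(1+w)^{q+2}-1-(q+2)w
\]
we obtain the identity
\[
w(1+w)V'+(2-qw)V=1 .
\]
Hence $(2-qw)V(w)=1$, and $w$ is real. Since $q$ is even, $V$ is convex on $\rr$, and $w$ is its minimum point. Then $V(w)\le V(-1)=1/(q+2)\le\frac14$, again a contradiction.

\emph{Case (III).} Put $b_0=\eps f_1'(\theta_\eps)$. Then $|b_0|\asymp\delta$ and $b_0\varrho>0$. At $u=0$ we have $F_1'=-F_2'=b_0$, and
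\begin{align*}
F_1''&=b_0\varrho\,(p-1+o(1)), & F_1'''&=b_0\varrho^2\big((p-1)(p-2)+o(1)\big),\\
F_2''&=-b_0\varrho\,(q-1+o(1)), & F_2'''&=-b_0\varrho^2\big((q-1)(q-2)+o(1)\big).
\end{align*}
The higher derivatives are $O(\delta|\varrho|^3)$. Let $\mu=\mu_{1,1}=\mu_{2,1}$, and introduce $\tilde v=v+\mu(s)$ and the central moments
\[
c_{i,2}=\mu_{i,2}-\mu^2,\qquad c_{i,3}=\mu_{i,3}-3\mu\,\mu_{i,2}+2\mu^3 .
\]
The contributions of $F_1'(0)$ and $F_2'(0)$ cancel. For bounded $v$ we are left with
\begin{align*}
\LL_\eps={}&\tfrac12b_0\varrho\,(p-q+o(1))\,\tilde v^2+O(\delta\varrho^2|\tilde v|)\\
&+\frac12\sum_{i=1,2}F_i''(0)\,c_{i,2}(s)+\frac16\sum_{i=1,2}F_i'''(0)\,c_{i,3}(s)+O(\delta|\varrho|^3).
\end{align*}
This gives the inequality at $v=\pm R_0$. It also shows that $\LL^*_\eps$ is given by the second line. The first sum is even in $s$ and the second is odd. The oscillation of a function bounds those of its even and odd parts. So it is enough to prove that one of the functions
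\[
(p-1)c_{1,2}-(q-1)c_{2,2},\qquad (p-1)(p-2)c_{1,3}-(q-1)(q-2)c_{2,3}
\]
is not constant.

Suppose that both are constant, and put $m=1/e>1$. By \eqref{eq:poles}, the vanishing of their leading coefficients at $s=\ci\pi/2$ reads
\begin{align*}
(p-1)(m-1)&=(q-1)\left(m-\tfrac12\right),\\
(p-1)(p-2)(m-1)(2m-1)&=(q-1)(q-2)\left(2m^2-\tfrac32m+\tfrac3{10}\right).
\end{align*}
The first equation excludes $q=1$, so $q\ge3$. It also gives $p-2>(q-2)(m-\frac12)/(m-1)$. Substituting in the second, we get
\[
2\left(m-\tfrac12\right)^3<(m-1)\left(2m^2-\tfrac32m+\tfrac3{10}\right),
\]
that is, $10m^2-6m+1<0$. This is impossible.
\end{proof}

\subsection{Part 3. Inner dynamics}

The motion on the axis is a one-dimensional Fermi--Ulam model, with Lagrangian $L(u,u')=L(u,0,u',0)$. We look for an almost invariant curve, on which the impacts take place at the times $U(y+2n)$. The error in the equation of motion is
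\[
\mathcal E(y)=\partial_{u'}L(U(y-2),U(y))+\partial_uL(U(y),U(y+2)).
\]
We define $G$ by $G(0)=0$ and $G'(y)=U'(y)\,\partial_{u'}L(U(y-2),U(y))$. Then
\begin{equation}\label{eq:identity}
U'(y)\,\mathcal E(y)=\frac{d}{dy}\Big(L(U(y),U(y+2))-G(y+2)+G(y)\Big).
\end{equation}

\begin{lemma}\label{lem:inner}
There are smooth $\Theta$-periodic functions $\phi_j$, depending smoothly on $\theta_\eps$ and with $\phi_j(0)=0$, such that $U(y)=y+\sum_{j=1}^M\eps^j\phi_j(\eps y)$ gives $\mathcal E=O(\eps^{M+3})$.
\end{lemma}

\begin{proof}
This is the usual Lindstedt construction. For $U$ of this form, $\mathcal E$ is a smooth function of $(\eps y,\eps,\theta_\eps)$, periodic in $\eps y$. By \eqref{eq:L}, it is $O(\eps^3)$ when $U(y)=y$. Adding $\eps^j\phi_j$ to $U$ changes it by $-2\eps^{j+2}\phi_j''+O(\eps^{j+3})$. By \eqref{eq:identity}, $U'\mathcal E$ has zero mean. Hence so does the leading term of $\mathcal E$ at each step, and we can solve for $\phi_j$.
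\end{proof}

We now describe the impacts by $y_n=U^{-1}(u_n)$, write $d_n=y_{n+1}-y_n-2$, and use the equivalent Lagrangian
\[
\hL(y,d,\eta,\eta')=L\big(U(y),\eta,U(y+2+d),\eta'\big)-G(y+2+d)+G(y)-\text{const},\qquad\hL(0,0,0,0)=0 .
\]
We call $\{d=0,\ \eta=\eta'\in\pi\zz\}$ the \emph{reference curve}. The \emph{frozen} Lagrangian $\hL^c(d,\eta,\eta')$ is defined by the same formulas, with $\beta$ and $\kappa$ replaced by their values at $u=0$, and $U$ by $U^c(y)=U'(0)y$. We denote by $L^c$ and $G^c$ the corresponding $L$ and $G$.

\begin{lemma}\label{lem:normal}
The following estimates hold together with any fixed number of derivatives.
\begin{itemize}
\item[(a)] $\hL$ is a smooth function of $(\eps y,d,\eta,\eta',\eps,\theta_\eps)$, of period $\Theta$ in $\eps y$. With $\Delta=2+d$,
\[
\hL=\frac{(\Delta-\ell)^2}{2\Delta}+\ell-2+O(\eps^2).
\]
\item[(b)] The function $A(y)=\hL(y,0,0,0)$ is $O(\eps^M)$. Both $\hL-A$ and $\hL^c$ vanish, with their differentials, on the reference curve.
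\item[(c)] The functions $U-U^c$, $G-G^c$ and $\hL-A-\hL^c$ are $O(\delta(1+|y|)^C)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq:L}, since $U'=1+O(\eps^2)$ and $G'=-\frac12+O(\eps^2)$.

For (b), note that $A'=U'\mathcal E$, that $A(0)=0$ and that $A$ has period $\Theta/\eps$. On the reference curve, $\partial_d\hL=0$ by the definition of $G$, and the derivatives in the angles vanish by symmetry. The same holds for $\hL^c$.

For (c), Taylor's formula shows that $\beta$ and $\kappa$ differ from their values at $u=0$ by $O(\delta(1+|u|)^C)$. On the axis, $L^c$ is a function of $u'-u$ whose second derivative is close to $\frac12$. So Lemma~\ref{lem:inner} gives
\[
U(y+2)-2U(y)+U(y-2)=O(\delta)\qquad\text{for }|y|\le1 .
\]
Now $U$ differs from its Taylor polynomial of degree $M$ by $O(\eps^M(1+|y|)^{M+1})$. On polynomials of degree at most $M$, the kernel of the second difference consists of the affine functions. Hence the Taylor coefficients of $U$ of orders $2,\dots,M$ are $O(\delta)$. This proves the estimate for $U-U^c$. The other two follow from the definitions.
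\end{proof}

\subsection{Part 4. Combination of the two dynamics}

From now on $\xi=(y_0,\eta_0)$ ranges in a fixed compact rectangle of the coordinates $(v,s)$, which contains a uniform neighborhood of all the $D_\eps$. These coordinates are given by \eqref{eq:hom}, with $y_0$ in place of $u_0$.

Lemma~\ref{lem:frozen} provides a homoclinic orbit $(y_n^c,\eta_n^c)$ of $\hL^c$ through $\xi$, with the energy of the reference curve. The condition on the energy means that $\partial_d\hL^c=0$ along the orbit. We have $|d_n^c|+|\sin\eta_n^c|\le C\lambda^{2|n|}$. We define
\[
S^+(\xi)=\sum_{n\ge0}(\hL-A)(y_n^c,d_n^c,\eta_n^c,\eta_{n+1}^c),
\]
and $S^-(\xi)$ as the same sum over $n<0$.

\begin{lemma}\label{lem:melnikov}
Uniformly in $\xi$, we have $S^++S^-=\LL_\eps+C_\eps+o(\chi)$, where $C_\eps$ does not depend on $\xi$.
\end{lemma}

\begin{proof}
The sum of $\hL^c$ along the frozen orbit does not depend on $\xi$. Indeed, all these orbits are stationary, and the boundary terms tend to zero by Lemma~\ref{lem:normal}(b).

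It remains to sum $\hL-A-\hL^c$. We may restrict the sum to $-n_0\le n<n_0$, with $n_0=\lceil\log^2\eps\rceil$, because the rest is smaller than any power of $\eps$. We write $\Ot$ for bounds that hold up to powers of $|\log\eps|$. Note that $\eps^M=O(\delta^2)$.

We expand to first order in the variations of $\beta$, $\kappa$, $U$ and $G$. They are $\Ot(\delta)$ by Lemma~\ref{lem:normal}(c). In the linear terms we may replace the frozen system and its orbit by the static ones, with an error $\Ot(\delta\delta')$. Along a static orbit of speed one, $\partial_uL=-\partial_{u'}L=\frac12$. Therefore the $n$-th term is
\begin{equation}\label{eq:first}
L^{(1)}_n-\Gamma(u_{n+1})+\Gamma(u_n)-\gamma+\Ot(\delta\delta'),\qquad \Gamma=G-G^c+\tfrac12(U-U^c).
\end{equation}
Here $u_n$ is given by \eqref{eq:hom}, and $\gamma=O(\delta)$ is a constant. The term $L_n^{(1)}$ is the first variation of the action of the $n$-th static chord, under the Taylor polynomials of the variations of $\beta$ and $\kappa$.

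The same expansion applies to the chord of the axis from $y$ to $y+2$. There $\hL-A-\hL^c=0$, and $L^{(1)}$ is the right-hand side of \eqref{eq:gauge} for $F=-3F_2/(e\beta_*^2)$. Up to $\Ot(\eps^M)$, the function $\Gamma$ is a polynomial of bounded degree. Such a polynomial is determined up to a constant by its first difference. Hence
\[
\Gamma(y)+\gamma y/2=\mathcal G_F(y)+\text{const}+\Ot(\delta\delta')\qquad\text{for }|y|\le3n_0 .
\]
We substitute this in \eqref{eq:first} and sum over $n$. Up to a negligible error, $u_{n_0}-u_{-n_0}=4n_0-2e$. So the sum is $\MM_1[F_1]+\HH[F]-\gamma e+\Ot(\delta\delta')$. Since $\HH[F]=\MM_2[F_2]$, the lemma follows from \eqref{eq:scales}.
\end{proof}

Next we connect two excursions by a true trajectory that follows the inner dynamics.

\begin{lemma}\label{lem:link}
Let $N\asymp\eps^{-K}$ be an integer such that $2N\eps\in\Theta\zz$. For small $\eps$, and for all $\xi=(y_0,\eta_0)$ and $\xi'=(y_0',\eta_0')$, there is a billiard trajectory with $N$ flights from $\xi$ to $(y_N,\eta_N)=(2N+y_0',\pi+\eta_0')$. It depends smoothly on $(\xi,\xi')$, satisfies $|X_u|=1+o(1)$ uniformly, and has action
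\begin{equation}\label{eq:link}
\sum_{n=0}^{N-1}\hL_n=S^+(\xi)+S^-(\xi')+O(\delta^2+1/N),
\end{equation}
where $\hL_n=\hL(y_n,d_n,\eta_n,\eta_{n+1})$.
\end{lemma}

\begin{proof}
Note that $2N$ is a period of $\hL$ in $y$, that $N\delta\to\infty$, and that $N^2\eps^M\to0$. Put
\[
\dn=\min(n,N-n),\qquad w_n=\delta\lambda^{\dn}+1/N,\qquad \bar w_n=\lambda^{\dn}+1/N .
\]

\emph{The equations.} The unknowns are $\eta_1,\dots,\eta_{N-1}$, the numbers $d_0,\dots,d_{N-1}$ subject to $\sum d_n=y_0'-y_0$, and a number $\nu$. Summing the equations for the times from the middle index $n_*=\lfloor N/2\rfloor$, we write the conditions of stationarity as
\begin{equation}\label{eq:EL}
\partial_d\hL_n-\sum_{j=n_*+1}^{n}\partial_y\hL_j-\nu=0\quad(0\le n<N),\qquad
\partial_{\eta'}\hL_{n-1}+\partial_\eta\hL_n=0\quad(0<n<N).
\end{equation}
For $n<n_*$ the sum means $-\sum_{n<j\le n_*}$. We measure sequences in the norm $\sup_n|\cdot|/w_n$, and $\nu$ in the norm $N|\nu|$.

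\emph{An approximate solution.} For $n\le n_*$ we take $(d_n,\eta_n)$ from the forward frozen orbit of $\xi$. For $n>n_*$ we take them from the backward frozen orbit of $\xi'$, with the index shifted by $N$ and the angle by $\pi$. We add to all the $d_n$ a common constant of size $O(1/N)$, so that the constraint holds, and put $\nu=0$.

The frozen orbits solve the frozen equations. By Lemma~\ref{lem:normal}(b) and (c), the first derivatives of $\hL-A-\hL^c$ along them are $O(\delta(1+\dn)^C\lambda^{2\dn})$. The added constant changes $\partial_y\hL_n$ by $O(\bar w_n/N)$, and the other first derivatives by $O(1/N)$. The mismatch at $n_*$ is exponentially small in $N$. So the error in \eqref{eq:EL} has norm $O(1)$.

\emph{The differential.} Consider a ball of any fixed radius around the approximate solution. In it, $|d_n|+|\sin\eta_n|=O(\bar w_n)$, and $\Delta_n-\ell_n=o(1)$ uniformly in $n$. A variation $(\dot d,\dot\eta,\dot\nu)$ of norm one has $\sum\dot d_n=0$. Hence
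\begin{equation}\label{eq:dy}
|\dot y_n|\le C(\delta+\dn/N),\qquad \bar w_n|\dot y_n|\le Cw_n .
\end{equation}
By Lemma~\ref{lem:normal}(a) and (b), the mixed second derivatives of $\hL_n$ that involve $y$ once are $O(\eps\bar w_n)$, and $\partial_y^2\hL_n=O(\eps\bar w_n^2+\eps^M)$. Also $\sum\bar w_j\le C$, and $w_j\le Cw_n$ for $j$ between $n$ and $n_*$. So all the terms with a derivative in $y$ contribute $o(1)$ to the norm of the differential of \eqref{eq:EL}. By Lemma~\ref{lem:normal}(a), throughout the ball this differential is within $o(1)$ of the operator
\begin{equation}\label{eq:D}
(\dot d,\dot\eta,\dot\nu)\longmapsto\Big(\zeta_n-\dot\nu,\ \ (\JJ\dot\eta)_n-\zeta_{n-1}\,\partial_{\eta'}\ell_{n-1}-\zeta_n\,\partial_\eta\ell_n\Big).
\end{equation}
Here
\[
\zeta_n=(\dot d_n-\dot\ell_n)/\Delta_n,\qquad \dot\ell_n=\partial_\eta\ell_n\,\dot\eta_n+\partial_{\eta'}\ell_n\,\dot\eta_{n+1},
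\]
and $\JJ$ is the Hessian of $\sum\ell_n$ in $\eta_1,\dots,\eta_{N-1}$. All coefficients are evaluated at the approximate solution.

\emph{Inversion of $\JJ$.} This matrix is tridiagonal. Its entries next to the diagonal are positive, by the twist property of convex billiards and by \eqref{eq:axis}. By the discrete maximum principle, $\JJ^{-1}$ is uniformly bounded in our norm if there is a positive sequence $W_n\le Cw_n$ with $-(\JJ W)_n\ge cw_n$.

Let $\JJ^*$ be the corresponding matrix on $n\ge1$ for the static orbit \eqref{eq:hom} through $\xi$, with entries $\tau_n>0$ in the positions $(n,n+1)$. The sequence $\psi_n=\partial_s\eta_n=\sech\sigma_n$ is a positive solution of the homogeneous recurrence. Variation of constants shows that
\[
W_n^+=\psi_n\sum_{i=0}^{n-1}\frac1{\tau_i\psi_i\psi_{i+1}}\sum_{j>i}\psi_j\lambda^j
\]
solves $-(\JJ^*W^+)_n=\lambda^n$, with $W_0^+=0$. Since $\lambda>\exp(-h)$, the ratio $W_n^+/\lambda^n$ has a finite positive limit. Define $W^-$ in the same way from the backward static orbit of $\xi'$, and put
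\[
W_n=\delta\,(W_n^++W^-_{N-n})+1/N .
\]
Fix a large $n_1$. For $\dn>n_1$, the ratios $W_{n\pm1}/W_n$ are at most $\lambda^{-2}$. By \eqref{eq:axis}, the $n$-th row of $\JJ$ is then as close as we wish to $(\beta^2/2,\ \beta^2-2,\ \beta^2/2)$, with the current value of $\beta$. The required inequality follows from \eqref{eq:lambda}. For $\dn\le n_1$ it holds because the rows of $\JJ$ converge to the static ones and $1/N=o(\delta)$.

\emph{Existence.} Given a right-hand side of norm one for \eqref{eq:D}, we solve for $\zeta$, and then for $\dot\eta$, in terms of $\dot\nu$. Both have norm $O(1+N|\dot\nu|)$. The constraint reads $\sum\Delta_n\zeta_n+\sum\dot\ell_n=0$. The first derivatives of $\ell_n$ are $O(\bar w_n)$, and $\sum\bar w_nw_n=o(1)$. So the constraint has the form $(2+o(1))N\dot\nu=O(1)$. Hence \eqref{eq:D} has a uniformly bounded inverse.

The contraction principle gives a unique solution of \eqref{eq:EL} in a ball of large fixed radius. It is smooth in $(\xi,\xi')$ by the implicit function theorem. Since $\Delta_n-\ell_n=o(1)$, its speed is $1+o(1)$.

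\emph{The action.} The solution is stationary. By Taylor's formula and \eqref{eq:dy}, its action differs from that of the approximate solution by $O(\sum w_n^2+N\eps^M)=O(\delta^2+1/N)$. Removing the constant added to the $d_n$ changes the action by $O(\sum\bar w_n/N)=O(1/N)$. The sum of the $A(y_n)$, and the tails of $S^\pm$, are also $O(1/N)$. This gives \eqref{eq:link}.
\end{proof}

\paragraph{End of the proof.} For integers $i\ge i_0$, with $i_0$ large, put
\[
m_i=\lceil i^{1-1/K}\rceil,\qquad N_i=\left\lceil\tfrac12\Theta\, m_i\,i^{1/K}\right\rceil,\qquad \eps_i=\frac{\Theta m_i}{2N_i}.
\]
Then $\eps_i=i^{-1/K}(1+O(1/i))$, so that
\begin{equation}\label{eq:steps}
N_i\asymp\eps_i^{-K},\qquad \eps_i/\eps_{i-1}=1+O(\eps_i^K).
\end{equation}
To a point $\xi_i=(y_0,\eta_0)\in D_{\eps_i}$ we associate the impact with
\[
\theta=\Theta\,(m_{i_0}+\dots+m_{i-1})+\theta_{\eps_i}+\eps_iU(y_0),\qquad\eta=\pi(i-i_0)+\eta_0 .
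\]
We join the $i$-th of these impacts to the next one by Lemma~\ref{lem:link}, with $\eps=\eps_i$ and $N=N_i$. The result is a trajectory that obeys the reflection law except possibly at the junctions.

Two different values of $\eps$ are used at each junction, and we must compare them. We have $\eps\,d\theta_\eps/d\eps=O(|\theta_\eps|)$. So, at a fixed impact, $\eps\,\partial_\eps y_0=O(1+|\theta_\eps|/\eps)$. By Lemmas~\ref{lem:frozen} and \ref{lem:normal}, the same bound holds for $\eps\,\partial_\eps(S^-+G(y_0))$. By \eqref{eq:steps} and \eqref{eq:scales}, both $y_0$ and $S^-+G(y_0)$ change by $o(\chi)$ when $\eps_i$ is replaced by $\eps_{i-1}$. In particular, the end points of each piece lie in the compact set allowed in Lemma~\ref{lem:link}.

Consider the action \eqref{eq:scaling} of the broken trajectory as a function of $\xi_i$, with the other junctions fixed. The exact term in \eqref{eq:scaling} cancels at the junction. By \eqref{eq:link} and \eqref{eq:scales}, up to an additive constant this function is
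\[
\frac1{\eps_i}\big(S^+-G(y_0)\big)\Big|_{\eps=\eps_i}+\frac1{\eps_{i-1}}\big(S^-+G(y_0)\big)\Big|_{\eps=\eps_{i-1}}+\frac{o(\chi)}{\eps_i}.
\]
By the comparison above and Lemma~\ref{lem:melnikov}, it equals, up to another constant,
\begin{equation}\label{eq:final}
\frac1{\eps_i}\big(\LL_{\eps_i}(\xi_i)+o(\chi)\big).
\end{equation}
The error is uniform with respect to all the junctions.

Take $i_1>i_0+1$ and fix $\xi_{i_0}$ and $\xi_{i_1}$. Minimize the total action, multiplied by the sign of Proposition~\ref{prop:outer}, over the compact set $\prod_{i_0<i<i_1}D_{\eps_i}$. If $i_0$ is large, that proposition and \eqref{eq:final} show that no component of a minimizer lies on the boundary of its rectangle. So the action is stationary at all the intermediate junctions, and we have a billiard trajectory. Letting $i_1\to\infty$ and extracting a diagonal subsequence, we obtain a trajectory defined for all large times.

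On its $i$-th piece,
\[
a|\dot x|=|X_\theta|+O(1)=(1+o(1))\,i^{1/K}.
\]
This piece is traversed after $m_{i_0}+\dots+m_{i-1}$ periods of the wall, and it lasts $m_i+o(1)$ periods. So $t/i^{2-1/K}$ has a finite positive limit. Therefore $a^2E/t^{2/(2K-1)}$ has a finite positive limit too. Since $\alpha=2/(2K-1)$, Theorem~\ref{thm:main} is proved. \qed

\end{document}
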